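\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{enumerate}
\usepackage[a4paper,margin=2.7cm]{geometry}

\newcommand{\N}{{\mathbb N}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ft}{\widetilde f}
\newcommand{\tef}{transcendental entire function}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Semiconjugacies of entire functions]{The structure of semiconjugacies\\ between transcendental entire functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

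\begin{abstract}
The fast escaping set was introduced by Bergweiler and Hinkkanen to study the equation $g\circ f=h\circ g$, in which an entire function $g$ semiconjugates two transcendental entire functions. We determine the structure of all solutions, with no hypothesis on growth, singular values or wandering domains. Every such $g$ is a limit of compositions of elementary semiconjugacies, followed by a map from an explicit list: a power, a Chebyshev polynomial, $e^z$, $\cos z$, $\cos\sqrt z$, or one of two maps of the punctured plane. We deduce that $g^{-1}(J(h))=J(f)$ in all cases.
\end{abstract}
\maketitle

\section{Introduction}

Let $f$ be a \tef, with iterates $f^n$, Fatou set $F(f)$ and Julia set $J(f)$. Write $M(r,f)=\max_{|z|=r}|f(z)|$, and let $M^n(r,f)$ denote the iterates of this function of $r$. For large $R$, the \emph{fast escaping set} is
\[
A(f)=\bigcup_{\ell\ge0}f^{-\ell}(A_R(f)),\quad\text{where } A_R(f)=\{z:|f^n(z)|\ge M^n(R,f)\text{ for } n\in\N\}.
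\]
This set underlies much of the work on the conjectures of Baker and Eremenko \cite{RS}, and it is the model for the sets defined by the iterated minimum modulus in \cite{ORS}. It was invented, however, for a different problem. Bergweiler and Hinkkanen \cite{BH} asked how the dynamics of two \tef s $f$ and $h$ are related when
\begin{equation}\label{semi}
g\circ f=h\circ g.
\end{equation}
They proved that $g^{-1}(J(h))=J(f)$ provided that $A(f)\subset J(f)$. The same conclusion is known when $g=\exp$ \cite{B} and when $g$ is elementary in the sense defined below \cite{BW}. For the case $h=f$ of permutable functions, see \cite{BRS} and the survey \cite{BR}.

In this paper we solve the equation \eqref{semi} itself. There are two evident sources of solutions. If $f=u\circ v$ and $h=v\circ u$, then $g=v$ is a solution, which we call \emph{elementary}. Also, a map which respects a discrete group of isometries descends to the quotient; for example, $e^z$ semiconjugates $z+e^z$ to $ze^z$. Our main result says that all solutions are built from these two constructions. We write $\C^*=\C\setminus\{0\}$, and $T_n$ is the Chebyshev polynomial of degree $n$.

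\begin{theorem}\label{main}
Let $f$ and $h$ be \tef s, and let $g$ be a non-constant entire function satisfying \eqref{semi}. Then there are $Z\in\{\C,\C^*\}$ and holomorphic maps $q:\C\to Z$, $\ft:Z\to Z$ and $\pi:Z\to\C$ such that
\[
g=\pi\circ q,\qquad q\circ f=\ft\circ q,\qquad \pi\circ\ft=h\circ\pi,
\]
and the following hold.
\begin{enumerate}[(a)]
\item The map $q$ is a limit of compositions of elementary semiconjugacies. That is, there are holomorphic maps $u_n,v_n,\iota_n$ between copies of $\C$ or $\C^*$ with
\[
f=u_0\circ v_0,\qquad v_n\circ u_n=u_{n+1}\circ v_{n+1},\qquad q=\iota_n\circ v_n\circ\dots\circ v_0,
\]
such that, for each compact $K\subset\C$ and all large $n$, the map $\iota_n$ is injective on $v_n\circ\dots\circ v_0(K)$.
\item Up to an automorphism of $Z$ and an affine map of the target, $\pi$ is one of
\begin{align*}
&z^n,\quad T_n(z),\quad e^z,\quad \cos z,\quad \cos\sqrt z, &&\text{if } Z=\C,\\
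&z,\quad z+1/z, &&\text{if } Z=\C^*.
\end{align*}
\end{enumerate}
\end{theorem}

Every map in this list occurs; see Section~\ref{examples}. Theorem~\ref{main} is the transcendental counterpart of the classification of semiconjugate polynomials \cite{MS} and of Pakovich's theorem on semiconjugate rational functions \cite{P}, which says that, once the elementary part is removed, the Galois closure of the semiconjugacy has genus $0$ or $1$. Those proofs depend on the finiteness of the degree. Here the main case is that in which $\pi$ has infinite degree.

As a first consequence, the hypothesis of Bergweiler and Hinkkanen can be removed whenever $g$ is entire.

\begin{theorem}\label{julia}
Under the hypotheses of Theorem~\ref{main}, we have $g^{-1}(J(h))=J(f)$.
\end{theorem}

For most functions $h$, only the first construction can occur.

\begin{corollary}\label{generic}
If every complex number has at least three simple preimages under $h$, then $Z=\C$ and $\pi$ is affine in Theorem~\ref{main}.
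\end{corollary}

We do not prove that the sequence in Theorem~\ref{main} part~(a) is finite.

\begin{question}
Is $v_n$ injective for all large $n$?
\end{question}

The proof studies the curves $g(x)=g(y)$, which $f\times f$ permutes. By iterating infinitely many points of one fibre of $g$ we obtain many rapidly growing solutions of $g(x_i)=g(x_j)$. The maximum principle forces these to lie almost on a one-parameter flow, and Liouville's theorem then makes them almost algebraically dependent. Since the fibres of $g$ are discrete, this dependence yields exact coincidences, and hyperbolic geometry turns these into algebraic curves.

Several of the tools are borrowed. Limits of $\log|F|/B$ are used as in Eremenko and Sodin \cite{ES}, and the auxiliary polynomial is a device used for functional equations by Steinmetz \cite{St}. Lemma~\ref{fatou} is a form of the averaging method \cite{Ne}, and Lemma~\ref{parallel} is in the spirit of work on groups of germs \cite{Na}. The quotient in Section~\ref{reduction} is of the kind used by Eremenko and Rubel \cite{ER}, and Picard's theorem plays the part taken by parabolic orbifolds in \cite{E,P}.

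The paper is organised as follows. In Section~\ref{reduction} we construct $q$. Section~\ref{local} contains local results about symmetries of holomorphic functions. The analytic core is Section~\ref{limits}, and in Section~\ref{degree} we deduce that certain curves have bounded degree. Theorem~\ref{main} is proved in Section~\ref{proofmain}, and Theorem~\ref{julia} and Corollary~\ref{generic} in Section~\ref{proofjulia}. Examples are given in Section~\ref{examples}.

\section{Reduction to primitive semiconjugacies}\label{reduction}

The \emph{hull} of a plane domain is its union with its bounded complementary components. We write $D(a,r)$ for a disc. The following classical facts go back to Bohr and P\'olya.

\begin{lemma}\label{hull}
\begin{enumerate}[(a)]
\item If $K$ is compact in a disc $D$, then there is $c>0$ such that, for $F$ holomorphic in $D$ and $a\in K$, the hull of $F(D)$ contains $D(F(a),c\diam F(K))$.
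\item If $f$ is transcendental and $r$ is large, then for every entire $G$ and $n\in\N$,
\[
M(4r,G\circ f^n)\ge M(4M^n(r,f),G).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The hull is simply connected, so (a) follows from Koebe's theorem. Part (b) follows by induction from (a), the maximum principle and the fact that $M(2r,f)/M(r,f)\to\infty$.
\end{proof}

If $R$ is large and $R'\ge M(4R,g)$, then $M^n(R',h)\ge M(4R,g\circ f^n)\ge M(4M^n(R,f),g)$. Hence, as in \cite{BH},
\begin{equation}\label{fast}
g(z)\in A_{R'}(h)\quad\text{implies}\quad z\in A_R(f).
\end{equation}
We often use the following observation, which holds because $M(r,g)$ is strictly increasing. If $g(x)=g(y)$, where $x,y$ are functions on a compact set $K$, then
\begin{equation}\label{surround}
\max_K|y|\ge r\quad\text{whenever } x(K)\supset\{|z|=r\}.
\end{equation}

A \emph{curve of $g$} is an irreducible component of $\{(x,y):g(x)=g(y)\}$. By \eqref{semi}, $f\times f$ maps each curve $\mathcal C$ into a curve, which we denote by $f(\mathcal C)$. We say that $\mathcal C$ \emph{collapses} if some $f^n(\mathcal C)$ is the diagonal. The semiconjugacy is \emph{primitive} if only the diagonal collapses. The same terms apply to semiconjugacies defined on $\C^*$.

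\begin{lemma}\label{quotient}
There is a factorisation as in Theorem~\ref{main} such that part~(a) holds and $\pi$ is primitive. The map $q$ is onto, and $q(z)=q(w)$ implies that $f^n(z)=f^n(w)$ for some $n$. If $Z=\C$, then $\ft$ is transcendental. If $Z=\C^*$, then $\ft=e^u$ with $u$ non-constant and holomorphic in $\C^*$.
\end{lemma}

\begin{proof}
Let $\mathcal R_n$ be the union of the curves which $f^n$ maps to the diagonal, and let $\mathcal R_\infty=\bigcup_n\mathcal R_n$. The curves form a locally finite family, and both projections of each curve are open maps. Thus the composition of two local branches, through $(z,w)$ and $(w,w')$, contains a branch through $(z,w')$. It follows that each $\mathcal R_n$, $n\le\infty$, is a closed equivalence relation with open quotient map $q_n$, so the quotient $Z_n$ is Hausdorff.

In a local coordinate in which $g$ is a power, $\mathcal R_n$ is given near the diagonal by a finite group of rotations. So $Z_n$ is a Riemann surface. It is an image of $\C$ and $g$ descends to it, so it is $\C$ or $\C^*$.

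Since $f\times f$ maps $\mathcal R_{n+1}$ into $\mathcal R_n$, we can define $u_n$ and $v_n$ by $u_n\circ q_{n+1}=q_n\circ f$ and $v_n\circ q_n=q_{n+1}$. Put $q=q_\infty$, and let $\ft,\pi,\iota_n$ be the induced maps. Part~(a) holds because only finitely many curves meet $K\times K$. A curve of $g$ lying over a collapsing curve of $\pi$ is eventually mapped into $\mathcal R_\infty$, so it lies in $\mathcal R_\infty$. Hence $\pi$ is primitive.

If $Z=\C$ and $\ft$ is a polynomial, then Lemma~\ref{hull} gives $\log M(M(r,f),q)=O(\log M(4r,q))$, which contradicts the convexity of $\log M(r,q)$ in $\log r$. If $Z=\C^*$, choose a path in $\C$ whose image under $q$ is a loop of winding number~$1$. Some $f^n$ maps this path to a closed loop. So $\ft^n$, and hence $\ft$, has winding number $0$.
\end{proof}

A \emph{system} is a tuple $(y_0,\dots,y_m)$ of non-constant holomorphic germs with $g(y_i)=g(y_j)$ for all $i,j$. It determines an irreducible component of $\{g(y_0)=\dots=g(y_m)\}\subset\C^{m+1}$. We call the normalisation $X$ of this component the \emph{surface} of the system, and regard the $y_j$ as functions on $X$. We denote the curve determined by $(y_i,y_j)$ by $\mathcal C_{ij}$.

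\begin{lemma}\label{gross}
For every large $R$, the function $y_0$ takes a value in $A_R(f)$ on $X$. The image of $X$ in $f^n(\mathcal C_{ij})$ is dense, for all $i,j$ and $n$.
\end{lemma}

\begin{proof}
By Gross's star theorem \cite{N}, finitely many branches of the inverse of an entire function can be continued simultaneously along almost every ray from any point. So $g\circ y_0(X)$ meets every non-degenerate continuum. The set $A_{R'}(h)$ contains such a continuum \cite[Theorem~1.1]{RS}, so the first statement follows from \eqref{fast}. For the second, apply Gross's theorem repeatedly to $h^n\circ g$. This shows that every path in $f^n(\mathcal C_{ij})$ starting at the image of the germ can be approximated by paths which lift to $X$.
\end{proof}

\section{Symmetries close to the identity}\label{local}

A holomorphic map $\sigma$ is a \emph{symmetry} of $G$ if $G\circ\sigma=G$. In this section $G$ is always non-constant and holomorphic in a domain containing the domains and images of its symmetries, with a margin where needed. The letters $c$ and $C$ denote positive constants, which may change from line to line. We first straighten a map that is close to the identity.

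\begin{lemma}\label{fatou}
Let $\tau=\id+v$, where $\vartheta/2\le|v|\le2\vartheta$ in $D(z_0,\delta)$, and let $1\le k\le\delta/(20\vartheta)$. Put
\[
E\psi(z)=\int_0^1\bigl(\psi(z+sv(z))-\psi(z)\bigr)\,ds,\qquad \phi'=\sum_{i=0}^{k-1}(-E)^i(1/v).
\]
Then $v\phi'=1+O(\vartheta/\delta)$ and $\phi\circ\tau-\phi=1+O(2^{-k})$ in $D(z_0,\delta/4)$.
\end{lemma}

\begin{proof}
Cauchy's estimate on $i$ nested discs gives $|vE^i(1/v)|\le4(8i\vartheta/\delta)^i$ in $D(z_0,\delta/2)$, for $i\le k$. Also $\phi\circ\tau-\phi=v(\phi'+E\phi')=1-v(-E)^k(1/v)$.
\end{proof}

For fixed $k$, the formula for $\phi'$ does not depend on $z_0$. The next lemma says that two small symmetries must be parallel.

\begin{lemma}\label{parallel}
There are absolute constants $c,C$ with the following property. Let $W\ge C$, $0<\theta\le1$ and $0\le\eta\le c\theta$. Let $\tau$ and $S=\id+\chi$ be symmetries of $G$ in $D(0,W)$, with $|\tau(z)-z-\theta|\le\eta\theta$ and $|\chi|\le1$. Then
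\[
|\im\chi(0)|+|\chi'(0)|\le C\bigl(e^{-cW/\theta}\sup|\chi'|+\eta/\theta\bigr).
\]
\end{lemma}

\begin{proof}
Fix $z_0\in D(0,W/3)$. Put $y=|\im\chi(z_0)|$, and let $\delta\le2/W$ be the supremum of $|\chi'|$ in $D(z_0,10(\theta+y))$. We claim that $y\le C(\eta+\delta(\theta+y))$.

Suppose not. Let $Q$ be the closed rectangle with centre $z_0$, width $2\theta$ and height $4y$, and let $p$ be a point where $|G|$ is largest on $Q$. Using $O(1/\theta)$ iterates of $\tau^{\pm1}$, we can move a point a bounded horizontal distance, to within $2\theta/3$ of any given real part, with vertical error $O(\eta)$.

Apply $S$ to $p$ and then move back above or below $z_0$. Alternatively, move $p$ above or below $S(z_0)$, apply $S^{-1}$ and move back. The two resulting points have imaginary parts $\im p\pm y+O(\eta+\delta(\theta+y))$, so one of them is interior to $Q$. As $G$ takes the value $G(p)$ there, this contradicts the maximum principle.

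The claim gives $y\le\theta$, and so $|\im\chi(z_0)|\le C(\eta+\theta\sup_{D(z_0,20\theta)}|\chi'|)$. Put $\mu(r)=\sup_{D(0,r)}|\chi'|$. The gradient estimate for harmonic functions gives $\mu(r)\le\frac12\mu(r+L\theta)+C\eta/\theta$ for $r+L\theta\le W/3$, where $L$ is a large absolute constant. Now iterate.
\end{proof}

\begin{lemma}\label{flow}
Let $U\to\infty$, let $e^{-U/4}\le\delta\le1$, and let $I$ be a segment of bounded length. Let $\tau=\id+v$ and $\sigma=\id+w$ be symmetries of $G$ in the $\delta$-neighbourhood of $I$, with $e^{-CU}\le|v|\le e^{-U}$ and $|w|\le e^{-U}$. Suppose that $|v|$ varies by a factor of at most $2$ on each disc $D(z,\delta)$, $z\in I$. Then there are a function $\phi$, depending only on $\tau$, and a real number $\chi$ such that, in the $c\delta$-neighbourhood of $I$,
\[
v\phi'=1+O(e^{-U/2}),\qquad \phi\circ\sigma-\phi=\chi+O(e^{-AU})\quad\text{for every } A,
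\]
uniformly in $\sigma$. In particular, $w=\chi v(1+O(e^{-U/2}))+O(e^{-AU})$.
\end{lemma}

\begin{proof}
Use Lemma~\ref{fatou} with $k=\lfloor U^2\rfloor$. Near a given point $z$, apply Lemma~\ref{parallel} in the coordinate $\theta\phi$, where $\theta=ce^U|v(z)|$. Here $W\ge ce^{3U/4}$ and $\eta=O(2^{-k})$. So the derivative and the imaginary part of $\phi\circ\sigma-\phi$ are $O(e^{-AU})$. Now integrate along $I$.
\end{proof}

We write $T(\zeta)=\zeta+2\pi i$.

\begin{lemma}\label{two}
Let $\eps\to0$ and $W\to\infty$, and let $k\le\eps^{-1/10}$ be a positive integer. Let $T$ and $S$ be symmetries of $G$ in the strip $|\re\zeta|<W$. Suppose that $S$ commutes with $T^k$ and is within $\eps$ of a translation by a bounded amount. Then eventually $S$ commutes with $T^2$.
\end{lemma}

\begin{proof}
Put $\omega=S^{-1}T^{-2}ST^2=\id+v$ and $\omega_l=T^{-l}\omega T^l=\id+v\circ T^l$. Then $v=O(\eps)$ and
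\begin{equation}\label{product}
\omega_0\omega_2\cdots\omega_{2k-2}=\id.
\end{equation}
Suppose that $v\not\equiv0$. We may assume that the maximum $e^{-U'}$ of $|v|$ on the imaginary axis is attained at $0$. By the three lines theorem, $\log|v|\le-(1-o(1))U'$ for $|\re\zeta|\le10$. Hence $\log|v|/U'\to-1$ in $L^1_{\rm loc}$. Along a subsequence, the convergence is uniform on some vertical segment $I$ of length $10$; see (S3) in Section~\ref{limits}.

So Lemma~\ref{flow} applies, with $U=0.9U'$, $\delta=e^{-U/4}$ and $\tau=\omega$. It shows that $\omega_l$ acts on $\phi$ as translation by a real number $\chi_l$, up to $O(e^{-AU})$, where $\chi_0=1$, $\chi_{l+k}=\chi_l$ and $|\chi_1|=e^{o(U)}$. Comparing values at $\zeta$ and $T\zeta$ in $I$, we obtain
\[
\chi_{l+1}=\chi_1\chi_l\bigl(1+O(e^{-U/2})\bigr)+O(e^{-AU}).
\]
Iterate this forwards if $|\chi_1|\le1$, and backwards otherwise. Since $k\le e^{U/8}$, we find that $\chi_{2l}\ge-e^{-U}$ for all $l$. Thus $\chi_0+\chi_2+\dots+\chi_{2k-2}\ge1/2$, which contradicts \eqref{product}.
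\end{proof}

\begin{lemma}\label{laurent}
Suppose that $|F|\le K$ and $|F\circ T-F|\le\eta$ on the square $|\re\zeta|,|\im\zeta|\le W$, where $W$ is large and $F$ is holomorphic. Then there is $H$, holomorphic and bounded by $CK$ for $\bigl|\log|x|\bigr|<W-1$, such that $F(\zeta)=H(e^\zeta)+O(W\eta)$ for $|\zeta|\le W/2$.
\end{lemma}

\begin{proof}
Let $H(x)$ be the contribution of the vertical sides to $\frac1{2\pi i}\oint F(w)e^w(e^w-x)^{-1}dw$, taken around the rectangle $|\re w|\le W$, $|\im w|\le\pi$. With $x=e^\zeta$, the integral around the translate of this rectangle centred at height $\im\zeta$ equals $F(\zeta)$. Its horizontal sides contribute $O(W\eta)$, and moving the vertical sides back costs $O(W\eta)$.
\end{proof}

\begin{lemma}\label{affine}
Let $G$ be entire with period $1$. Let $S$ be a symmetry of $G$ in $D(s_0,W)$, where $W\to\infty$, with $S'=\lambda+o(1)$ and $|\lambda|=1$. Then, in $D(s_0,cW)$, the map $S$ is within $e^{-cW}$ of an affine map with real slope.
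\end{lemma}

\begin{proof}
By Lemma~\ref{parallel}, the symmetry $S^{-1}(S(s)+1)=s+1/\lambda+o(1)$ equals $s+b+O(e^{-cW})$ in $D(s_0,W/4)$, with $b$ real. So $S(s)-s/b$ has period $b$ up to $O(e^{-cW})$, and its oscillation is $O(W)$. By Lemma~\ref{laurent} and Cauchy's estimates for Laurent coefficients, it is constant up to $O(e^{-cW})$ in $D(s_0,cW)$.
\end{proof}

\section{Rapidly growing solutions of $g(x)=g(y)$}\label{limits}

In this section $g$ is a fixed \tef. All other objects depend on an integer $m\to\infty$, which we suppress, and we pass to subsequences freely. Let $B=B_m\to\infty$. A quantity is \emph{negligible} if it is $O(e^{-AB})$ for every $A$.

If $F$ is holomorphic and $\log|F|/B$ is locally bounded above, then we may assume that $\log|F|/B$ tends to a function $[F]$, which is either subharmonic or identically $-\infty$. In the first case the functions and their gradients converge in $L^1_{\rm loc}$; see \cite[Theorems~3.2.12 and~3.2.13]{H}. We need three standard consequences. The last two assume that $[F]\not\equiv-\infty$.

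\begin{enumerate}[(S1)]
\item For compact $K$, we have $\limsup\max_K\log|F|/B\le\max_K[F]$.
\item For almost every $z$, we have $\log|F(z)|/B\to[F](z)$, and $F(z+\zeta/B)/F(z)\to e^{\alpha\zeta}$ locally uniformly in $\zeta$, where $\alpha=2\partial[F](z)$.
\item On almost every horizontal or vertical segment, $\log|F|/B$ converges uniformly to $[F]$, which is absolutely continuous there. For almost every $z$, the function $[F]$ is uniformly close to $[F](z)$ on most such segments across a small square centred at $z$.
\end{enumerate}

For (S2), note that the mean of $|F'/(BF)-\alpha|$ over $D(z,L/B)$ tends to $0$ for almost every $z$, along a subsequence. This excludes zeros, by the argument principle, and the limit follows by integration. Statement (S3) follows from Fubini's theorem and Lebesgue differentiation. We call a point \emph{typical} if it avoids the exceptional null sets of the countably many functions in use and is a density point of the sets in use.

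We now consider functions $x_j$, $j\in J$, where $J\subset\{0,1,\dots\}$, and one further function $x_*$. They are holomorphic in discs which exhaust $\C$, and each $x_j$ is defined for large $m$. We assume the following.

\begin{enumerate}[(H1)]
\item The functions $g(x_j)$ and $g(x_*)$ are all equal, and $x_i\not\equiv x_j$ for distinct $i,j\in J$.
\item The functions $\log|x_j|/B$ and $\log|x_*|/B$ are bounded above on compact sets, with bounds independent of $j$.
\item All of $[x_j]$ and $[x_*]$ are at most $1/2$ for $\re z<-1$, and $|x_*(0)|=e^B$.
\end{enumerate}

We say that $x_i$ and $x_j$ are \emph{linked} if there are a disc $D$ and $c>0$ such that, for large $m$, the map $(x_i,x_j)$ sends at least $cB$ points of $D$ to a single point in the normalisation of a curve of $g$. We say that $g$ has \emph{periodic type} if $g(s^\nu)$ has period $1$, for $\nu=1$ or $\nu=2$.

\begin{theorem}\label{linked}
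Assume (H1)--(H3). Then each $[x_j]$ is unbounded above. If $J$ is infinite, then along a subsequence there is an infinite subset of $J$ in which all pairs are linked. If $g$ has periodic type, then all pairs are linked.
\end{theorem}

We need four lemmas.

\begin{lemma}\label{common}
There are a subharmonic function $u\ge[x_j]$ and a set $E$ of positive measure, on which $u>0$ and $\nabla u\ne0$, such that at typical $z\in E$, for all $i,j$,
\[
[x_j](z)=[x_j'](z)=u(z),\qquad \frac{x_j(z+\zeta/B)}{x_j(z)}\to e^{2\partial u(z)\zeta},\qquad \Bigl|\frac{x_i(z)}{x_j(z)}\Bigr|\to1.
\]
\end{lemma}

\begin{proof}
We treat $*$ as one of the indices. If $\nabla[x_j]\ne0$ at a typical point, then $x_j$ covers a circle on a disc of radius $O(1/B)$, by (S2). So \eqref{surround} shows that $\nabla[x_j]=0$ almost everywhere on $\{[x_j]>[x_i]\}$.

Let $u$ be the regularised supremum of the $[x_j]$. It is the limit of finite maxima, with convergence of gradients, so $\nabla u=0$ almost everywhere on $\{u>[x_i]\}$. By (H3), the set $E=\{u>0,\nabla u\ne0\}$ has positive measure. The assertions now follow from (S2) and \eqref{surround}.
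\end{proof}

In particular $[x_j]$ is non-constant, and so unbounded above. Next we use the discreteness of the fibres of $g$. Fix a disc $\Delta$ such that $g$ is univalent in the concentric disc of twice the radius.

\begin{lemma}\label{tame}
Fix $i\in J$. There are a disc $D$ and constants $c,A_0>0$ such that the following holds for each $j$ and all large $m$. For $b$ in a subset of $\Delta$ of area at least $c$, there are at least $cB$ points $z\in D$ such that $x_i(z)=b$, $x_i'(z)\ne0$, and $g$ is univalent in $D(x_j(z),e^{-A_0B})$.
\end{lemma}

\begin{proof}
Let $V$ be the mean of $\log|x_i-b|$ over $b\in\Delta$. Its Riesz measure $\mu$ is the mean of the counting measures of the $b$-points of $x_i$. We have $|V|\le CB$ locally, and $V/B\to\max([x_i],0)$. This limit is non-negative and non-constant, so it is not harmonic. Hence $\mu(D)\ge cB$ for some disc $D$. By Jensen's formula, each $b\in\Delta$ is taken at most $CB$ times in $D$.

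By Lemma~\ref{common}, the functions $[x_j']$ are bounded in $L^1_{\rm loc}$, uniformly in $j$. The Riesz representation of $\log|x_j'|$, Fubini's theorem and the bound on $V$ give
\[
\int_D\bigl|\log|x_j'|\bigr|\,d\mu\le CB^2,
\]
and similarly for $x_i'$. So, for a suitable fixed $A$, both derivatives exceed $e^{-AB}$ on a subset of $D$ carrying half of $\mu(D)$.

Let $z$ be in this subset, with $x_i(z)\in\Delta$. By Cauchy's estimates, $x_j$ and $g(x_j)=g(x_i)$ are univalent in $D(z,e^{-CB})$. By Koebe's theorem, the image of this disc under $x_j$ contains $D(x_j(z),e^{-A_0B})$.
\end{proof}

Let $z$ be such a point. Suppose that $x_i(z')=b$, $x_i'(z')\ne0$ and $|x_l(z')-x_j(z)|<e^{-A_0B}$. Then $x_l$ near $z'$ and $x_j$ near $z$ are the same function of $x_i$. Taking $z'=z$ and using (H1), we obtain
\begin{equation}\label{separation}
\max_{\overline D}|x_l-x_j|\ge e^{-A_0B},\quad\text{for } l\ne j.
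\end{equation}

\begin{lemma}\label{dependent}
Suppose that for every disc $D$ and every $A$ there is $d$ with the following property. For large $m$ there is a polynomial $Q$, of degree at most $d$ in each variable and with largest coefficient of modulus $1$, such that $|Q(x_i,x_j)|\le e^{-AdB}$ on $D$. Then $x_i$ and $x_j$ are linked.
\end{lemma}

\begin{proof}
We can choose $b$ in Lemma~\ref{tame} so that some coefficient of $Q(b,\cdot)$ is bounded away from $0$. At each of the $cB$ points, $x_j$ is then within $e^{(C-A)B}$ of one of the at most $d$ roots of $Q(b,\cdot)$. If $A>A_0+C$, then points belonging to the same root give the same branch of the curve at the same point.
\end{proof}

We say that a set of the functions $x_j$ is \emph{uniformised} if there are a fixed segment $I$, constants $c,C>0$ and a function $w$ on $I$ with the following property. For each $x_j$ in the set, each $k$ and all large $m$,
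\begin{equation}\label{unif}
x_j=\sum_{|l|\le k}a_lw^l+O(e^{(C-ck)B}),\quad\text{with } |a_lw^l|\le e^{(C-c|l|)B},\quad\text{on } I.
\end{equation}

\begin{lemma}\label{aux}
Any two members of a uniformised set are linked.
\end{lemma}

\begin{proof}
Take $k=d^2$. A polynomial $Q$ of degree $d$ in each variable has $(d+1)^2$ coefficients. So we can choose it such that, when the two sums in \eqref{unif} are substituted, the coefficient of $w^l$ vanishes for $|l|\le d^2/2$. After normalisation, $|Q(x_i,x_j)|\le e^{(Cd-cd^2)B}$ on $I$, with new constants independent of $d$. On any fixed disc we have $|Q(x_i,x_j)|\le e^{CdB}$. By the two constants theorem, the first bound therefore holds on any given disc, again with new constants. So Lemma~\ref{dependent} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{linked}]
First let $g$ have periodic type, and let $z\in E$ be typical. On a disc of radius $c/B$ about $z$, the function $x_j^{1/\nu}$ is obtained from $x_i^{1/\nu}$ by a symmetry of $g(s^\nu)$. By Lemma~\ref{common}, Lemma~\ref{affine} applies with $W\ge e^{cB}$. Eliminating the roots gives a normalised $Q$ of degree at most $2$ with $|Q(x_i,x_j)|\le\exp(-e^{cB})$ on a disc of radius $c/B$. By the two constants theorem, $Q(x_i,x_j)$ is negligible on every compact set. So Lemma~\ref{dependent} applies.

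Now let $J=\{0,1,\dots\}$. By Lemma~\ref{aux} it is enough to find an infinite uniformised set.

\smallskip
{\it Step 1: The functions are almost proportional}. Put $W_{ij}=x_ix_j'-x_i'x_j$. Near a typical $z\in E$, use the coordinate $\zeta=\log x_i$ and write $\log x_j=\zeta+\chi(\zeta)$, where $|\chi|\le\pi+o(1)$. This map and $T$ are symmetries of $g(e^\zeta)$, on discs of arbitrarily large radius.

We have $\chi'=W_{ij}/(x_i'x_j)$. If $[W_{ij}]\not\equiv-\infty$, then (S2) shows that $\chi'$, divided by its central value, tends to an exponential function. Its exponent is $\partial([W_{ij}]-2u)/\partial u$. By Lemma~\ref{parallel} with $\tau=T$, this exponent is bounded away from $0$. So
\begin{equation}\label{gradient}
|\nabla([W_{ij}]-2u)|\ge c|\nabla u|\quad\text{almost everywhere on } E,
\end{equation}
with $c$ absolute. This inequality passes to finite maxima and then to $\sup_j[W_{0j}]$, unless that function is $-\infty$. The supremum is at most $2u$, and a gradient vanishes almost everywhere on a level set. Hence the supremum is less than $2u$ almost everywhere on $E$.

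Choose a typical $z_0\in E$ and put $u_0=u(z_0)$. By (S1) and (S3) there are $\eps>0$ and a small rectangle $Q_0$ about $z_0$, on which $u\le u_0+\eps$, such that on $\partial Q_0$ we have $|x_0|\ge e^{(u_0-\eps)B}$ and $|W_{0j}|\le e^{(2u_0-14\eps)B}$, for each $j$. Integrating $(x_j/x_0)'$ along $\partial Q_0$ and using the maximum principle, we obtain constants $c_j$ with
\begin{equation}\label{prop}
|x_j-c_jx_0|\le e^{(u_0-10\eps)B}\ \text{ on } Q_0,\qquad |c_j|\to1.
\end{equation}

\smallskip
{\it Step 2: Two alternatives}. We show that, after passing to an infinite subset of $J$ and relabelling, one of the following holds.

\begin{enumerate}
\item[(R)] There are a typical $z_1\in E$, a number $\eps_1>0$, numbers $\theta\to0$ with $|\theta|\ge e^{-CB}$, and functions $x,y$ with $g(x)=g(y)=g(x_0)$, such that on a fixed neighbourhood of $z_1$,
\[
y=(1+\theta)x+O(|\theta|e^{(u_1-\eps_1)B}),\qquad x_j=c_j'x+O(e^{(u_1-\eps_1)B}),
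\]
where $u_1=u(z_1)$ and $|c_j'|\to1$.
\item[(T)] There is a segment $I\subset Q_0$ on which $\log|x_0'|/B$ and $\log|x_1-x_0|/B$ converge uniformly, $[x_0']>u_0-2\eps$, and $[x_0']-[x_1-x_0]$ is not constant. Also $|x_i-x_j|=O(e^{(u_0-4\eps)B})$ on $Q_0$, for all $i,j$.
\end{enumerate}

By Ramsey's theorem we may assume that the inequality $|c_i-c_j|\ge e^{-5\eps B}$ holds eventually for all pairs, or for none. In the first case, a diagonal choice gives a pair with $c_i-c_j\to0$. Then (R) holds with $x=x_i$, $y=x_j$ and $z_1=z_0$.

In the second case the last statement of (T) holds. Put $d=x_1-x_0$ and $E_0=E\cap Q_0\cap\{u>u_0-\eps\}$. By \eqref{separation}, $[d]\not\equiv-\infty$. If $\nabla[d]\ne\nabla u$ almost everywhere on $E_0$, then (S3) gives the segment in (T). Otherwise $\nabla[d]=\nabla u$ on a subset of $E_0$ of positive measure. Since $[W_{01}]\le[d]+u$, it follows from \eqref{gradient} that this inequality is strict at a typical point $z_1$ of that subset. Integrating $(d/x_0)'$ as in Step~1 gives (R), with $x=x_0$, $y=x_1$ and $\log|\theta|/B\to[d](z_1)-u_1<0$.

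\smallskip
{\it Step 3: Case (T)}. By (S1) and Cauchy's estimates, $x_0'$ and $d$ are almost constant on discs centred on $I$ of some radius $\delta=e^{-o(B)}$. In the $\delta$-neighbourhood of $I$ we can therefore solve $x_0\circ\sigma_j=x_j$, with $|\sigma_j-\id|\le e^{-\eps B}$. These maps are symmetries of $g\circ x_0$. Lemma~\ref{flow}, with $\tau=\sigma_1$, gives a function $\phi$ with $\phi'\sim x_0'/d$, and constants $\chi_j$ such that $\phi\circ\sigma_j-\phi-\chi_j$ is negligible.

By \eqref{separation} and the two constants theorem, $e^{-CB}\le|\chi_i-\chi_j|\le e^{CB}$, with $C$ independent of $i\neq j$. Let $\eps'>0$ be small compared with $\eps$ and with the oscillation of $[x_0']-[d]$ on $I$. By Ramsey's theorem, after multiplying $\phi$ by a constant, we have
\[
e^{-\eps'B}\le|\chi_i-\chi_j|\le1
\]
for all pairs in an infinite set. We relabel this set as $\{0,1,\dots\}$, and translate the $\chi_j$ so that $\chi_0=0$.

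Let $v=\lim\log|\phi'|/B$ on $I$ and $v^*=\max_Iv$. Then $v\ge\eps-\eps'$, and $v$ has the oscillation just mentioned. For $z\in I$, the original function $x_0$, expressed in the coordinate $\phi$ near $\sigma_0(z)$, is a power series
\[
\Psi_z(\chi)=\sum_la_l(z)\chi^l,\qquad |a_l(z)|\le e^{(C-l(v(z)-\eps'))B},\qquad a_l'=(l+1)\phi'a_{l+1},
\]
and $x_j(z)-\Psi_z(\chi_j)$ is negligible. Here we use the exact translate $\phi(z)+\chi_0$, in the old normalisation, as the centre.

Consider the divided differences
\[
L_k(z)=\sum_{j=0}^k x_j(z)\prod_{i\le k,\ i\ne j}(\chi_j-\chi_i)^{-1}.
\]
These functions are holomorphic in discs which exhaust $\C$. On $I$, up to a negligible error, $L_k$ is $a_k$ plus a combination of the later $a_l$ whose coefficients are at most $2^l$. So $|L_k|\le e^{(C-k(v-\eps'))B}$ on $I$. On $D(0,\Lambda)$ we have $|L_k|\le e^{(C_\Lambda+k\eps')B}$.

Let $I^*\subset I$ be a segment on which $v\ge v^*-\eps'$. The harmonic measure of $I^*$ in $D(0,\Lambda)\setminus I^*$ tends to $1$ on $I$ as $\Lambda\to\infty$. Taking $\Lambda$ large, we deduce that
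\[
|L_k|\le e^{(C-k(v^*-4\eps'))B}\quad\text{on the whole of } I,
\]
with $C$ independent of $k$. The same bound follows for $a_k$. Indeed, the terms $a_l$ with $l$ beyond some fixed $K(k)$ already satisfy it, and we use downward induction from $K(k)$ to $k$.

Choose a segment $I'\subset I$ on which $v\le v^*-6\eps'$, fix $z'\in I'$ and put $w=\phi-\phi(z')$. The path $\phi(I')$ has length at most $e^{(v^*-5\eps')B}$. Taylor's formula along this path gives
\[
x_j=\sum_{l<k}a_l(z')(w+\chi_j)^l+O(e^{(C-k\eps')B})\quad\text{on } I',
\]
and $|a_l(z')|(|w|+1)^l\le e^{(C-l\eps')B}$. So the $x_j$ are uniformised.

\smallskip
{\it Step 4: Case (R)}. We begin with an observation. Suppose that $\tau(\zeta)=\zeta+\theta(1+o(1))$ is a symmetry of $g(e^\zeta)$ in a disc of radius $\delta B$, where $\delta>0$ is fixed. Lemma~\ref{fatou} gives a coordinate in which $\tau$ is a translation, up to a relative error $e^{-cB/|\theta|}$. By Lemma~\ref{parallel}, both $T$ and any symmetry $S$ with bounded displacement are translations in this coordinate, up to negligible errors. Hence
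\begin{equation}\label{commute}
S\circ T-T\circ S\ \text{ is negligible in a concentric disc of radius } c\delta B.
\end{equation}

Suppose first that $x$ has no zeros in some fixed disc about $z_1$. Then $\log|x|/B$ converges there to a harmonic function with non-zero gradient at $z_1$. So $\zeta=\log x$ is a coordinate near $z_1$, covering a disc of radius $\delta B$. We apply \eqref{commute} with $\tau=\log y$ and $S=\log x_j$. By Lemma~\ref{laurent}, the $x_j$ are uniformised by $w=x$ on a short segment through $z_1$.

Otherwise we may assume that $x$ has zeros tending to $z_1$. Choose a typical $z_2\in E$ with $u_1-\eps_1/2<u(z_2)<u_1$. Choose $\eps'>0$ with $u(z_2)<u_1-5\eps'$, and put $R_l=e^{(u_1-l\eps')B}$. The Riesz measure of $[x]$ has no atom at $z_1$. So, by (S3), there is a bounded component of $\{|x|<R_1\}$ near $z_1$ on which $x$ has degree $o(B)$. There is thus an annulus of modulus tending to $\infty$, between the radii $R_2$ and $R_1$, which contains none of the corresponding critical values.

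By Lemma~\ref{two}, $y$ is at most two-valued as a function of $x$ over this annulus. So $(x,y)$ maps a topological disc properly onto a surface with at most two sheets over a disc $|x|<r$, where $r\ge R_2$. This surface is simply connected, so it has at most one branch point.

If there is no branch point in $|x|<R_3$, let $\rho$ be a branch of $y$ there. Otherwise, \eqref{commute} shows that the two branches differ negligibly on $|x|=\sqrt{R_2R_3}$. By the maximum principle they differ negligibly inside this circle too, and we let $\rho$ be their mean. In both cases $\rho$ is holomorphic in $|x|<R_3$, it differs negligibly from a symmetry of $g$, and $\rho(x)=(1+\theta)x+O(|\theta|e^{(u_1-\eps_1)B})$.

Thus $\rho$ has a fixed point $a=O(e^{(u_1-\eps_1)B})$. In the coordinate $\zeta=\log(x-a)$ it has the form $\zeta+\theta(1+o(1))$. Apply Lemma~\ref{fatou} in the half-plane $\re\zeta<\log R_4$. The resulting function $\theta\phi'=1+o(1)$ is periodic, so it is a holomorphic function of $x$ near $a$. Exponentiating a suitable multiple of $\phi$, we obtain a holomorphic function $\xi(x)=(x-a)(1+o(1))$ in $|x-a|<R_4$. In the coordinate $\log\xi$, the map $\rho$ is a translation by $\theta(1+o(1))$, up to a negligible error.

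The functions $\xi(x_j)$ are defined on a fixed disc about $z_2$, where $u<u_1-5\eps'$. We repeat the proof of \eqref{gradient} for $\xi(x_0)$ and $\xi(x_j)$, at typical points of $E$ in this disc at which $u>u_1-\eps_1/2$ and $|x_0|$ is not comparable to the modulus of the branch point. This time we take $\tau$ to be the symmetry close to $\rho$. Since $\theta\to0$, Lemma~\ref{parallel} shows that no finite exponent is possible. So the Wronskian of $\xi(x_0)$ and $\xi(x_j)$ is negligible.

Hence, on a segment given by (S3), $\xi(x_j)$ is a bounded constant multiple of $w=\xi(x_0)$, up to a negligible error. Since $|w|\le R_4e^{-cB}$, the Taylor series of $\xi^{-1}$ shows that the $x_j$ are uniformised.
\end{proof}

\section{Curves of bounded degree}\label{degree}

We return to the equation \eqref{semi}. For a curve $\mathcal C$ of $g$, let $\deg\mathcal C$ be the supremum of the numbers $N$ with the following property. After possibly exchanging the coordinates, $\mathcal C$ contains the graphs of $N$ holomorphic functions $y_l(x)$ on a common disc, with $f^n\circ y_l\not\equiv f^n\circ y_{l'}$ for all $l\ne l'$ and all $n$. If $g$ is primitive, this is just the largest number of sheets of $\mathcal C$ over either coordinate.

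\begin{theorem}\label{bounded}
Let $g$ be transcendental. Let $\omega_j$, $j\in J$, be non-constant germs with $g(\omega_i)=g(\omega_j)$, such that no curve $\mathcal C_{ij}$ with $i\ne j$ collapses. Suppose that $J$ is infinite, or that $J$ has two elements and $g$ has periodic type. Then $\sup_n\deg f^n(\mathcal C_{ij})<\infty$ for some $i\ne j$.
\end{theorem}

\begin{lemma}\label{valence}
Let $Y_W$ denote either $\{|s|<e^W\}$ or $\{e^{-W}<|s|<e^W\}$. Suppose that $P$ is holomorphic and bounded by $e^{CW}$ in $Y_{2W}$, and has oscillation at least $1$ on $Y_W$. If $W$ is large, then the valence of $P$ in $Y_W$ is bounded in terms of $C$.
\end{lemma}

\begin{proof}
The Laurent coefficients satisfy $|a_l|\le e^{(C-2|l|)W}$. So some non-constant term of bounded index is at least $e^{-C'W}$ on the circles $W\le\bigl|\log|s|\bigr|\le3W/2$, and it dominates the sum of all terms of large index. For any $b$, a single term of $P-b$, of bounded index, therefore dominates on suitable circles in this range. Now apply Rouch\'e's theorem.
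\end{proof}

\begin{proof}[Proof of Theorem~\ref{bounded}]
{\it Step 1: Choice of three discs}. Fix $m$. Regard the germs $\omega_j$, $j\le m$, as functions of a coordinate $t$ on the universal cover of their surface, which is a disc or the plane.

By Lemma~\ref{gross} we can choose $\rho_0$ so that the following holds for all $i,j,n_0,N\le m$ with $\deg f^{n_0}(\mathcal C_{ij})>N$. The disc $|t|\le\rho_0$ contains $N+1$ points whose images in $f^n(\mathcal C_{ij})$, for every $n\ge n_0$, are distinct and have one coordinate in common.

Put $x_j=f^n\circ\omega_j$ and $\beta(r)=\log\max\{|x_j(t)|:|t|\le r,\ j\le m\}$. By Lemma~\ref{gross} again, there are radii $\rho_0<\rho_1<\dots<\rho_6$ such that, for each $l$ and some $\rho_l'<\rho_{l+1}$, we have $\beta(\rho_l')/\beta(\rho_l)\to\infty$ as $n\to\infty$.

We claim that there are $r\in(\rho_l,\rho_{l+1})$ and $\delta>0$ such that $\delta\to0$ and $\beta(r)/\beta(\rho_l)\to\infty$ as $n\to\infty$, and
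\begin{equation}\label{doubling}
\beta(r-\delta)=\beta(r)/2,\qquad \beta(r+k\delta/2)\le2^k\beta(r)\quad\text{for } k\le m.
\end{equation}
To see this, define $r_p$ by $\beta(r_p)=2^p$, and put $\delta_p=r_p-r_{p-1}$. The number of the $r_p$ in $(\rho_l,\rho_l')$ tends to $\infty$, so some $\delta_p$ in the upper half of this range is small. If \eqref{doubling} fails for $r_p$ and $\delta_p$, then some $p'>p$ has $\delta_{p'}<\delta_p/2$ and $r_{p'}<r_p+m\delta_p/2$. We replace $p$ by $p'$ and repeat. The total distance travelled is at most $m$ times the first $\delta_p$, so the process stops.

Do this for $l=0,2,4$, and call the three values of $\beta(r)$ respectively $B_1,B_2,B_3$. We now choose $n=n(m)\ge m$ so large that $1/\delta$ and $B_p/\beta(\rho_{2p-2})$ dominate the constants below that depend only on $m$. Then we let $m\to\infty$.

For each $p$, let $t_p$ be a point of $|t|=r$ at which $\beta(r)$ is attained, by a function $x_*$. In the coordinate $z$ given by $t=t_p(1+\delta z/r)$, hypotheses (H1)--(H3) hold with $B=B_p$. Applying Theorem~\ref{linked} three times, we obtain a fixed pair $i\ne j$ which is linked in all three coordinates.

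Write $\Delta_p(L)$ for the disc $|z|<L$ in the $p$th coordinate. For large fixed $L$, it contains $cB_p$ points with the same image under $\Phi=(x_i,x_j)$, and $|x_i|$ and $|x_j|$ both take values greater than $e^{2B_p}$ and less than $e^{B_p}$ in it. Here $\Phi$ maps into the normalisation $X$ of $f^n(\mathcal C_{ij})$. We may assume that $X$ is hyperbolic, by passing to a relatively compact subdomain containing $\Phi(\{|t|\le\rho_6\})$.

It is enough to show that both coordinate functions $P$ on $X$ have valence at most some fixed $N$ on $\Phi(\{|t|\le\rho_0\})$, for infinitely many $m$. The choice of $\rho_0$ then gives $\deg f^{n_0}(\mathcal C_{ij})\le N$ for every $n_0$.

\smallskip
{\it Step 2: The simply connected case}. Suppose that, for some $p$ and some $L'\to\infty$, the set $\Phi(\Delta_p(L'))$ lies in a simply connected subdomain of $X$. Let $s$ map this subdomain conformally onto a disc centred at $0$, with the multiple point at $0$, and normalise so that $\sup_{\Delta_p(L)}|s|=1$.

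Since $s$ has $cB_p$ zeros in $\Delta_p(L)$, its maximum on a larger fixed disc exceeds $e^{3B_p}$. By Lemma~\ref{hull}, we have $|P|\le e^{CB_p}$ for $|s|<e^{2B_p}$. So Lemma~\ref{valence} bounds the valence of $P$ in $|s|<e^{B_p}$.

As in the proof of that lemma, a single term of $P$ dominates on some circle in $1<|s|<e^{B_p}$, and there $|P|>e^{B_p}$. The image of the disc $|t|\le|t_p|$ cannot cross this circle. So it lies in $|s|<e^{B_p}$, as required.

\smallskip
{\it Step 3: The remaining case}. We may now assume that none of the three sets $\Phi(\Delta_p(L))$ lies in a simply connected subdomain of $X$. Their hyperbolic diameters are as small as we please, by the Schwarz lemma, and hence so is the injectivity radius at $\Phi(t_p)$. The injectivity radius grows at most exponentially with distance. So $\Phi(\{|t|\le\rho_5\})$ lies in one component of the thin part of $X$, which is conformally an annulus or a punctured disc \cite[Chapter~D]{BP}.

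Let $s$ be a round coordinate in this component, and put $F=\log s\circ\Phi$ and $y=\log|s|$. Let $F_p$ be a value of $F$ at the multiple point in $\Delta_p(L)$. Put $y_p=\re F_p$ and $d_p=\diam F(\Delta_p(L))$, so that $d_p\ge2\pi$.

The function $e^{F-F_p}-1$ has $cB_p$ zeros in $\Delta_p(L)$, and its modulus is at least $1/2$ somewhere there. Hence, on a larger fixed disc, the diameter of the image of $F$ exceeds any given multiple of $B_p+d_p$. By Lemma~\ref{hull}, for each $\Lambda$ there is $C$ such that
\begin{equation}\label{band}
|P|\le e^{CB_p}\quad\text{for } |y-y_p|\le\Lambda(B_p+d_p).
\end{equation}
Write $P=\sum a_ls^l$. Since $P$ has oscillation at least $1$ on $\Phi(\Delta_p(L))$, it follows from \eqref{band} with $\Lambda=2$ that $d_p=O(B_p)$, and that
\begin{equation}\label{active}
|a_l|e^{ly_p}\ge e^{-CB_p}\quad\text{for some } l\ne0.
\end{equation}
Let $\eta_+$ be the infimum of those $y$ for which $|a_l|e^{ly}\ge1$ for some $l>0$. Define $\eta_-$ similarly, as a supremum with $l<0$. By \eqref{band} and \eqref{active}, each $y_p$ is within $O(B_p)$ of $\eta_+$ or of $\eta_-$. So there are $p<p'$ with $|y_p-y_{p'}|=O(B_{p'})$.

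Let $Y=\diam F(\{|t|\le\rho_{2p-1}\})$. Lemma~\ref{hull} shows that either $Y\le C(m)$, or $|P|\le e^{\beta(\rho_{2p})}$ for $|y-y_p|\le c(m)Y$. With \eqref{active}, this gives $Y\le C(m)\beta(\rho_{2p})=o(B_{p'})$.

Thus $\Phi(\{|t|\le\rho_0\})$ lies in a band $|y-y_{p'}|=O(B_{p'})$. By \eqref{band} with a larger $\Lambda$, Lemma~\ref{valence} applies to this band, for both coordinate functions. This completes the proof.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{proofmain}

By Lemma~\ref{quotient} it remains to identify $\pi$. We use two classical facts.

First, a curve in $Z\times Z$ with finitely many sheets over both coordinates has finite area in the product of two spheres. So it is algebraic, by the theorems of Bishop \cite{Bi} and Chow.

Second, suppose that $\ft$ maps one algebraic curve coordinatewise into another. The induced map has an essential singularity at some puncture. By Picard's theorem, the normalisation of the second curve is $\C$ or $\C^*$.

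\smallskip
{\it Case 1: $Z=\C$ and $\pi$ is a polynomial}. Let $X$ be the surface of the system of all branches of $\pi^{-1}$, that is, the Galois closure of $\pi$. By primitivity, $\ft$ maps this system to another complete system of branches. So $X$ is $\C$ or $\C^*$. The map $\pi$ is induced by an inclusion of two finite groups of automorphisms of $X$, both with quotient $\C$. These groups are cyclic if $X=\C$ and dihedral if $X=\C^*$. So $\pi$ is $z^n$ or $T_n$.

\smallskip
{\it Case 2: $Z=\C$ and $\pi$ is transcendental}. We write $f,g$ for $\ft,\pi$. Call two germs with the same image under $g$ \emph{related} if the curve they determine and all its images under $f$ are algebraic. This is an equivalence relation. By Theorem~\ref{bounded}, any infinite set of branches of $g^{-1}$ at a point contains two related ones. So some class is infinite.

Consider finite systems of related germs whose class is infinite. By primitivity, $f$ maps each such system to another, and does not decrease the degree of $y_0$ on its surface. The surface $X$ of the image system is $\C$ or $\C^*$, and the coordinates are Laurent polynomials $P_j$ which together separate generic points of $X$.

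By \eqref{surround}, at each puncture the $P_j$ have poles of the same order $k$, with leading coefficients of the same modulus. By Lemma~\ref{two}, they are all functions of $P_0^{1/2}$ near the puncture. Hence $k\le2$. So all these systems have degree at most $4$.

Choose a system of maximal degree, with $X=\C$ or $\C^*$. Adding a further related germ does not increase the degree, so every germ in the class is a regular function on $X$. We thus have infinitely many functions $P_j$ on $X$ with the same composition $G=g\circ P_j$.

If $\sigma$ is a local map of $X$ with $P_i\circ\sigma=P_i$, then each $P_j\circ\sigma$ is related to $P_i$, and so is regular on $X$. Hence $\sigma$ is an automorphism of $X$. Thus each $P_i$ is the quotient map for a subgroup of the discrete group $\Gamma$ of automorphisms of $X$ that preserve $G$.

If $\Gamma$ is finite, then infinitely many $P_i$ have the same subgroup, and so they differ by affine maps. Then $g$ has an infinite group of affine symmetries. This is a discrete group of isometries, so it contains a translation.

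If $\Gamma$ is infinite, then $X\ne\C^*$, since a non-constant holomorphic function on $\C^*$ is invariant under only finitely many automorphisms. So $X=\C$, the function $G$ is periodic and $P_0$ has degree at most $2$.

In both cases, after an affine change of variable, $g$ has periodic type. Theorem~\ref{bounded} now shows that \emph{every} curve of $g$ is algebraic. On a branch at infinity we have $y\sim\lambda x$ with $|\lambda|=1$, by \eqref{surround}. By Lemma~\ref{affine}, the second derivative of $y^{1/\nu}$ with respect to $x^{1/\nu}$ decays faster than any power, and so it vanishes. Thus every curve has the form
\begin{equation}\label{lines}
y^{1/\nu}=\pm x^{1/\nu}+b.
\end{equation}
So the fibres of $g(s^\nu)$ are the orbits of an infinite discrete group of maps $\pm s+b$, which is cyclic or dihedral. Up to affine maps, $g$ is therefore $e^z$ or $\cos z$ if $\nu=1$, and $\cos\sqrt z$ if $\nu=2$.

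\smallskip
{\it Case 3: $Z=\C^*$}. Here $\ft=e^u$. The periodic function $\pi\circ\exp$ semiconjugates $F=u\circ\exp$ to $h$. Let $\mathcal C$ be a curve of $\pi$ other than the diagonal, and let $\widehat{\mathcal C}$ be a curve of $\pi\circ\exp$ lying over it. Since $F$ has period $2\pi i$ and $\pi$ is primitive, the number of sheets of $\mathcal C$ over either coordinate is at most $\deg F(\widehat{\mathcal C})$. By Theorem~\ref{bounded}, every curve of $\pi$ is therefore algebraic.

So $\ft(\mathcal C)$ has normalisation $\C^*$, and its coordinates are monomials $as^k$ and $bs^l$. The convex function $\log M(e^r,\pi)$ is then invariant under an affine map of slope $l/k$. Since it is not constant, $|k|=|l|$. Hence $\ft(\mathcal C)$ is the graph of an automorphism of $\C^*$ preserving $\pi$. By primitivity, $\mathcal C$ has one sheet over each coordinate, and so is the graph of a M\"obius map $\gamma$.

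By primitivity again, the map $\mathcal C\mapsto\ft(\mathcal C)$ is injective. It takes values among the finitely many automorphisms of $\C^*$ that preserve $\pi$. So every curve is the graph of such an automorphism, and $\pi$ is the quotient map for a finite group $\Gamma$.

For $\gamma\in\Gamma$ we have $u\circ\gamma=\pm u+b$. If the sign is $+$, then $b=0$, because $\gamma$ has finite order. In that case the graph of $\gamma$ collapses, so $\gamma=\id$. Thus $\Gamma$ has order at most $2$. If it has order $2$, then it contains the map $z\mapsto e^b/z$. So $\pi$ is $z$ or $z+1/z$. \qed

\section{Julia sets: proofs of Theorem~\ref{julia} and Corollary~\ref{generic}}\label{proofjulia}

\begin{proof}[Proof of Theorem~\ref{julia}]
The function $g$ maps repelling periodic points of $f$ to repelling periodic points of $h$, so $g(J(f))\subset J(h)$.

Suppose that $U$ is a component of $F(f)$ and that $g(U)$ meets $J(h)$. Then $g(U)$ contains both a point of $A(h)$ and a periodic point of $h$. By \eqref{fast}, $U$ meets $A(f)$, so $U\subset A(f)$ by \cite[Theorem~1.2]{RS}. Hence some $w\in A(f)$ has its orbit in finitely many fibres of $g$.

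If $\pi$ has finite degree, then $q$ takes the same value at two points of this orbit. By Lemma~\ref{quotient}, $w$ is preperiodic, which is a contradiction.

Otherwise $Z=\C$. By Lemma~\ref{quotient}, $F(f)$ is a union of fibres of $q$. So $q(F(f))$ is open, is forward invariant under $\ft$, and misses the infinite set $q(J(f))$. By Montel's theorem, $q(U)\subset F(\ft)$. The argument above, applied to $\pi$, then gives a point of $A(\ft)$ whose orbit lies in finitely many fibres of $\pi$.

In the variable $z^{1/\nu}$, each fibre of $\pi$ is a finite union of arithmetic progressions. The curve $y^{1/\nu}=x^{1/\nu}+1$ is mapped by $\ft$ into a curve of the form \eqref{lines}. Hence $|\ft(z)|\le C(1+|z|)$ on each fibre. The orbit therefore grows at most exponentially, which is impossible in $A(\ft)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{generic}]
If $\pi$ is not an affine map of $\C$, then it has one or two singular values. Let $a$ be one of them, and choose a simple preimage $b$ of $a$ under $h$ which is not a singular value of $\pi$. All branches $\varphi$ of $\pi^{-1}$ are holomorphic near $b$. By primitivity, the maps $\ft\circ\varphi\circ h^{-1}$ are distinct branches of $\pi^{-1}$, holomorphic near $a$, and their number is the degree of $\pi$. This is false for each remaining map in the list of Theorem~\ref{main}.
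\end{proof}

\section{Examples}\label{examples}

Our examples show that no map can be removed from the list in Theorem~\ref{main}. In the first three, $f$ maps each curve of $g$ to itself. So the semiconjugacy is primitive and $\pi=g$.

\begin{example}
The map $z^n$ semiconjugates $ze^{z^n}$ to $ze^{nz}$, and $e^z$ semiconjugates $z+e^z$ to $ze^z$.
\end{example}

\begin{example}
The function $\psi(z)=z+\sin z$ commutes with all the maps $\pm z+2\pi k$. So there are \tef s $f$ and $h$ with $f(z^2)=\psi(z)^2$ and $h(\cos z)=\cos\psi(z)$. Then $\cos z$ semiconjugates $\psi$ to $h$, and $\cos\sqrt z$ semiconjugates $f$ to $h$.
\end{example}

\begin{example}
Let $\psi(z)=z+\sin nz$. Define $f$ and $h$ by $f(\cos z)=\cos\psi(z)$ and $h(\cos nz)=\cos n\psi(z)$. Then $T_n\circ f=h\circ T_n$.
\end{example}

The last example shows that the punctured plane is needed, even though $f$, $g$ and $h$ are all entire.

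\begin{example}
If $f=g=h=\exp$, then $q=\exp$, $Z=\C^*$ and $\pi(z)=z$.

Now let $f(z)=\sin z$, $g(z)=\cos z$ and $h(z)=\cos\sqrt{1-z^2}$. The curves $y=x+2\pi k$ collapse, whereas the curves $y=-x+2\pi k$ are all mapped to the invariant curve $y=-x$. Hence $Z=\C^*$ and
\[
q(z)=e^{iz},\qquad \ft(z)=\exp\bigl(\tfrac12(z-1/z)\bigr),\qquad \pi(z)=\tfrac12(z+1/z).
\]
\end{example}

\begin{thebibliography}{99}

\bibitem{BP} R. Benedetti and C. Petronio, \emph{Lectures on hyperbolic geometry}, Springer, 1992.

\bibitem{BRS} A.M. Benini, P.J. Rippon and G.M. Stallard, Permutable entire functions and multiply connected wandering domains, \emph{Adv. Math.} 287 (2016), 451--462.

\bibitem{B} W. Bergweiler, On the Julia set of analytic self-maps of the punctured plane, \emph{Analysis} 15 (1995), 251--256.

\bibitem{BH} W. Bergweiler and A. Hinkkanen, On semiconjugation of entire functions, \emph{Math. Proc. Cambridge Philos. Soc.} 126 (1999), 565--574.

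\bibitem{BR} W. Bergweiler and L. Rempe, The escaping set in transcendental dynamics, arXiv:2507.11370.

\bibitem{BW} W. Bergweiler and Y. Wang, On the dynamics of composite entire functions, \emph{Ark. Mat.} 36 (1998), 31--39.

\bibitem{Bi} E. Bishop, Conditions for the analyticity of certain sets, \emph{Michigan Math. J.} 11 (1964), 289--304.

\bibitem{E} A.E. Eremenko, Some functional equations connected with the iteration of rational functions, \emph{Leningrad Math. J.} 1 (1990), 905--919.

\bibitem{ER} A. Eremenko and L.A. Rubel, The arithmetic of entire functions under composition, \emph{Adv. Math.} 124 (1996), 334--354.

\bibitem{ES} A.E. Eremenko and M.L. Sodin, The value distribution of meromorphic functions and meromorphic curves from the point of view of potential theory, \emph{St. Petersburg Math. J.} 3 (1992), 109--136.

\bibitem{H} L. H\"ormander, \emph{Notions of convexity}, Birkh\"auser, 1994.

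\bibitem{MS} A. Medvedev and T. Scanlon, Invariant varieties for polynomial dynamical systems, \emph{Ann. of Math.} 179 (2014), 81--177.

\bibitem{Na} I. Nakai, Separatrices for non solvable dynamics on $\C,0$, \emph{Ann. Inst. Fourier} 44 (1994), 569--599.

\bibitem{Ne} A.I. Neishtadt, The separation of motions in systems with rapidly rotating phase, \emph{J. Appl. Math. Mech.} 48 (1984), 133--139.

\bibitem{N} R. Nevanlinna, \emph{Analytic functions}, Springer, 1970.

\bibitem{ORS} J.W. Osborne, P.J. Rippon and G.M. Stallard, The iterated minimum modulus and conjectures of Baker and Eremenko, arXiv:1609.06644.

\bibitem{P} F. Pakovich, On semiconjugate rational functions, \emph{Geom. Funct. Anal.} 26 (2016), 1217--1243.

\bibitem{RS} P.J. Rippon and G.M. Stallard, Fast escaping points of entire functions, \emph{Proc. London Math. Soc.} 105 (2012), 787--820.

\bibitem{St} N. Steinmetz, \"Uber die faktorisierbaren L\"osungen gew\"ohnlicher Differentialgleichungen, \emph{Math. Z.} 170 (1980), 169--180.

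\end{thebibliography}

\end{document}
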